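\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\B{\mathbb{B}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\GW{\mathrm{GW}}
\def\cc{\mathcal{C}}
\def\gg{\mathcal{G}}
\def\m{\mathcal{M}}
\def\S{\mathcal{S}}
\def\W{\mathbf{W}}
\def\q{\mathbf{q}}
\def\dd{\mathrm{d}}
\def\ve{\varepsilon}
\def\nv{\mathsf{v}}
\def\nE{\mathsf{e}}

\title{Scaling limits of maps with large faces on orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that bipartite Boltzmann maps with large faces have a scaling limit in the Gromov--Hausdorff--Prokhorov sense, in every fixed genus and with any fixed number of macroscopic boundary faces. The limit depends only on the tail exponent $\alpha\in(1,2)$, the genus and the boundary lengths, and has Hausdorff dimension $2\alpha$. This extends the theorem of Curien, Miermont and Riera from the sphere to all compact orientable surfaces. We cut the coding mobile into finitely many pieces, find each of them inside a planar map, and transfer the metric by adapting an argument that Le Gall and Riera used for hull complements in the Brownian disk.
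\end{abstract}

\section{Introduction}

Random maps with large faces form a family of models of random geometry outside the Brownian universality class. They are Boltzmann bipartite maps whose face degrees have a heavy tail of index $\alpha\in(1,2)$, and they arise as gaskets of critical $O(n)$ loop models \cite{BBG}. Le Gall and Miermont \cite{LGM} obtained subsequential scaling limits in the planar case, and Marzouk \cite{Mar,Mar2} extended this to more general planar models. Uniqueness of the limit was proved by Curien, Miermont and Riera \cite{CMR}, who call it the stable carpet when $\alpha\geq3/2$ and the stable gasket when $\alpha<3/2$. In the Brownian class, the passage from the sphere \cite{LG,Mie} to other orientable surfaces was started by Bettinelli \cite{Bet} and completed by Bettinelli and Miermont \cite{BM1,BM2}. The present work solves the same problem for maps with large faces, for which, as far as we know, even tightness was open in positive genus.

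Let us describe the model. We fix nonnegative weights $\q=(q_k)_{k\geq1}$ and assume that, for some $z>1$,
\begin{equation}\label{mu}
\mu(0):=z^{-1},\qquad \mu(k):=z^{k-1}\binom{2k-1}{k-1}q_k\quad(k\geq1)
\end{equation}
is a probability measure with mean one such that $\mu(k)\sim c_\q k^{-1-\alpha}$, where $c_\q>0$ and $\alpha\in(1,2)$. This is the setting of \cite{LGM}. We set
$$\ell_n:=\big(\Gamma(-\alpha)\,c_\q\,z\,n\big)^{1/\alpha}.$$
We also fix integers $g,b\geq0$ with $(g,b)\neq(0,0)$, a vector $\lambda\in(0,\infty)^b$, and integers $h_{n,i}$ such that $h_{n,i}/\ell_n\to\lambda_i$. Consider rooted bipartite maps of genus $g$ with $n$ vertices and $b$ distinct marked faces of degrees $2h_{n,1},\ldots,2h_{n,b}$. The weight of such a map is the product of $q_{\deg(f)/2}$ over its unmarked faces. Let $\m_n$ be chosen with probability proportional to its weight.

Our main result (Theorem \ref{main}) states that the vertex set of $\m_n$, with its graph distance divided by $\sqrt{2\ell_n}$ and its uniform measure, converges in distribution to a compact measure metric space $\S$. The law of $\S$ depends only on $(\alpha,g,\lambda)$, and its dimension is $2\alpha$. We also find that, for $b=0$, the total weight of these maps is asymptotic to a constant times $n^{(2+1/\alpha)(g-1)}$. We do not determine the homeomorphism type of $\S$.

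The space $\S$ is built on a one-face map of genus $g$, called the scheme. Each edge of the scheme is replaced by a labeled stable looptree with two distinguished points. Each vertex is replaced by a macroscopic loop, on which further looptrees are grafted. The metric $D^*$ is then defined from the labels by the same formula as in the plane. In contrast with the Brownian case, where only cubic schemes survive, schemes with vertices of any degree contribute to the limit.

Let us comment on the proofs and on their sources. Every subsequential limit $D$ of the distances satisfies $D\leq D^*$, and the problem is the reverse bound. The re-rooting argument of \cite{LG} would give it if one model of genus $g$ were already known to converge to $\S$, but no such model is available. We use instead the idea by which Le Gall and Riera \cite{LGR} proved the spatial Markov property of Brownian disks (see \cite{MR} for a recent application of that property). They observe that the data coding a region have the law of the data coding a reference space. They then show that distances inside the region can be read from these data, because short chains and short paths away from its boundary do not see the rest of the space \cite[Sections 4.3, 5 and 6.2]{LGR}. They go from a known space to one of its regions. We go from the regions to an unknown space, with the planar space of \cite{CMR} as the reference (Lemma \ref{local} and Proposition \ref{transfer}).

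Our regions are bounded by geodesics rather than by level lines. Cutting along geodesics is the method of \cite{LG,BM1,BM2}, but we need no limit theorem for the intrinsic metrics of the pieces. Schemes come from \cite{CMS,Cha}, and were used for scaling limits in \cite{Bet}. Heavy tails cause a new difficulty here: labels must be consistent around the cycles of the scheme, and the probability of this event has to be bounded using both the edges and the loops (Proposition \ref{domination}).

Section 2 collects preliminaries, including the planar results that we use. Section 3 decomposes the coding mobile and discards degenerate configurations. Section 4 constructs $\S$ and proves convergence of the coding. Section 5 identifies the limiting metric.

\section{Preliminaries}

We write $N:=zn$ and $\ell:=\ell_n$, so that $N$ is a constant multiple of $\ell^\alpha$. The letters $C,c$ denote positive constants that do not depend on $n$.

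\subsection{Labeled contours}

A \emph{labeled contour} $\cc$ is a finite cyclic sequence of \emph{corners}, with integer labels such that $L(i+1)\geq L(i)-1$, and with an equivalence relation under which equivalent corners have the same label. The successor of $i$ is the first corner after $i$ with label $L(i)-1$, or an extra point $v_*$ if $L(i)$ is minimal. The graph $G(\cc)$ has the equivalence classes and $v_*$ as vertices, and has one edge from each corner to its successor. Its distance $d$ satisfies
\begin{equation}\label{bound}
|L(i)-L(j)|\leq d(i,j)\leq L(i)+L(j)-2\min_{[i,j]}L+2,
\end{equation}
where $[i,j]$ is either cyclic interval between $i$ and $j$. For the upper bound, follow successors from $i$ and $j$ until they merge. Inserting an equivalent copy of a corner next to it does not change $d$.

A \emph{mobile} of genus $g$ is a one-face map of genus $g$, properly colored in black and white and rooted at a white corner. Its white vertices carry integer labels, with label $0$ at the root, which decrease by at most $1$ from one white corner to the next. The white corners thus form a labeled contour, in which equivalence means incidence to the same vertex. We use the bijection of \cite{BDG}, extended to genus $g$ in \cite{Cha} (see also \cite{Bet2}). Rooted bipartite maps of genus $g$ with a distinguished vertex correspond two-to-one to mobiles of genus $g$. The graph of the map is $G(\cc)$, and faces of degree $2k$ correspond to black vertices of degree $k$. Since the number of vertices is fixed, distinguishing one does not bias $\m_n$.

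Let $\T=\R/\sigma\Z$ with $\sigma>0$. A sequence $(\cc_n)$ \emph{converges to} $(Z,\sim)$ if the number of corners divided by $N$ tends to $\sigma$ and if, once the corners are placed at regular intervals on $\T$:
\begin{itemize}
\item the labels divided by $\sqrt{2\ell}$ converge uniformly to a continuous function $Z$;
\item the set of pairs of equivalent corners converges in the Hausdorff sense to a closed subset $\sim$ of $\T^2$.
\end{itemize}
We then set
$$D^\circ(s,t):=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\min_{[t,s]}Z\Big),\qquad D^*(s,t):=\inf\sum_{i=0}^pD^\circ(s_i,t_i),$$
where the infimum is over all chains with $s_0=s$, $t_p=t$ and $t_{i-1}\sim s_i$ for $1\leq i\leq p$. Thus $D^*$ is the largest pseudo-metric below $D^\circ$ that vanishes on $\sim$, and it is continuous. Let $D_n$ be the distance of $G(\cc_n)$ divided by $\sqrt{2\ell}$, viewed as a function on $\T^2$.

\begin{lemma}\label{subseq}
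If $(\cc_n)$ converges, every subsequence has a further subsequence along which $D_n$ converges uniformly to a pseudo-metric $D$ with $|Z_s-Z_t|\leq D(s,t)\leq D^*(s,t)$. The space $\T/\{D=0\}$ is then the Gromov--Hausdorff limit of the rescaled graphs, and is geodesic. Suppose that one corner can be chosen in each class so that their empirical measure tends to the uniform measure on $\T$. Then the convergence also holds in the Gromov--Hausdorff--Prokhorov sense.
\end{lemma}

\begin{proof}
By \eqref{bound} and the triangle inequality, the functions $D_n$ are asymptotically equicontinuous, and any limit lies between $|Z_s-Z_t|$ and $D^\circ$. It vanishes on $\sim$, hence is at most $D^*$. The correspondence induced by the corners has distortion tending to $0$, and the edge lengths tend to $0$. This gives the other assertions.
\end{proof}

We call the limit $(Z,\sim,D)$ \emph{maximal} if $D=D^*$.

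\subsection{Labeled trees}

Let $(S_k)$ be the random walk with steps distributed as $\P(S_1=i)=2^{-i-2}$, $i\geq-1$, and set $p_k(x):=\P(S_k=x)$. The steps are centered with variance $2$, so the local limit theorem gives $\max p_k\leq Ck^{-1/2}$ and $p_k(0)\geq ck^{-1/2}$. Conditionally on $S_k=0$, the walk is uniform among $\binom{2k-1}{k-1}$ paths.

Let $\GW$ be the law of a Galton--Watson tree with offspring distribution $\mu$, labeled as follows. The root has label $0$. Independently for each vertex with $k\geq1$ children, the labels of the children relative to their parent are $S_1,\ldots,S_k$ conditioned on $S_k=0$.

The vertices in depth-first order form a labeled contour, whose equivalence relation is generated by identifying each vertex with its last child. This is the contour of a planar mobile with its root corner doubled \cite{JS,Mar}. Vertices with $k\geq1$ children correspond to black vertices of degree $k$, and leaves correspond to white vertices. We call the number $|T|$ of leaves the \emph{size} of $T$. Under $\GW(\cdot\mid|T|=m)$, the associated map is a planar Boltzmann map with $m+1$ vertices. If $W$ is the \L ukasiewicz path of $T$, two corners $i<j$ are equivalent if and only if $W_i=W_j=\min_{[i,j]}W$.

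The white vertices form a critical aperiodic Galton--Watson tree whose offspring distribution is attracted to a stable law of index $\alpha$ \cite{LGM}. Let $\tilde S$ be the associated centered walk. A forest of $k$ independent trees has size $m$ with probability $f_k(m)=\frac km\P(\tilde S_m=-k)$. By the local limit theorem,
\begin{equation}\label{size}
\GW(|T|=m)\sim\frac{\varrho_0}{m\ell_m},\qquad \varrho_0:=\frac1{\alpha\Gamma(1-1/\alpha)}.
\end{equation}
If $\tilde S_m=-k$, one half of the walk has increment at most $-k/2$. This has probability at most $Ce^{-k/\ell_m}$, because $\E[\exp(-2\tilde S_j/\ell_m)]\leq C$ for $j\leq m$. Applying the local limit theorem to the other half gives $f_k(m)\leq Ck(m\ell_m)^{-1}e^{-k/\ell_m}$. In particular, for all $k\geq1$,
\begin{equation}\label{forest}
f_k(m)\leq\frac Cn\,e^{-ck/\ell}\quad\text{if }\tfrac n2\leq m\leq2n,\qquad\qquad
f_k(m)\leq Ck^{-\alpha}e^{-ck/\ell}\quad\text{if }m\leq2n.
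\end{equation}

In an infinite forest, the events that successive vertices are leaves are independent with probability $1/z$. Large deviations are therefore exponentially unlikely, whereas \eqref{size} is polynomial. It follows that, given $|T|=m$, the number of vertices divided by $zm$ tends to $1$ in $L^2$, and the leaves are asymptotically uniformly spread along the contour. The leaves of an unconditioned forest are uniformly spread as well.

Let $\B$ be the measure on pairs $(T,u)$, where $u$ is a vertex of $T$, that gives mass $\GW(T)$ to each pair. By the preceding remarks, uniformly for $m/n$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{Bsize}
\B(|T|=m)\sim\frac N{n\ell}\,\varrho(m/n),\qquad\varrho(\sigma):=\varrho_0\,\sigma^{-1/\alpha}\mathbf 1_{\{\sigma>0\}}.
\end{equation}

\subsection{The planar limit}

Let $X$ be the stable process without negative jumps such that $\E[e^{-\theta X_t}]=e^{t\theta^\alpha}$. Its L\'evy measure has density $\pi(x):=x^{-1-\alpha}/\Gamma(-\alpha)$. Attach to each jump, of size $\Delta_s$, an independent Brownian bridge $B_s$ of duration $\Delta_s$. The label process is the continuous version \cite{LGM} of
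$$Z_t:=\sum_{s\leq t}B_s\Big(\big(X_s-\inf_{[s,t]}X\big)\wedge\Delta_s\Big).$$
Let $\sim$ be the reflexive and symmetric relation such that, for $s<t$, we have $s\sim t$ if and only if $X_{s-}=X_t=\inf_{[s,t]}X$. It describes the identifications in the stable looptree \cite{CK,CMR}. We call $(X,Z)$ a \emph{stable forest of width} $\kappa$ when $X$ is stopped on hitting $-\kappa$. We call it a \emph{stable excursion of duration} $\sigma$ when $X$ is replaced by an excursion of that duration. We use two known results.

\begin{itemize}
\item[(A)] \cite{LGM,Mar}. Divide time by $N$, \L ukasiewicz paths by $\ell$ and labels by $\sqrt{2\ell}$. A tree conditioned to have size $m_n\sim\sigma n$ converges in distribution to a stable excursion of duration $\sigma$. A forest of $k_n\sim\kappa\ell$ independent trees converges to a stable forest of width $\kappa$. The topology is that of Skorokhod for $X$ and the uniform one for $Z$.
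\item[(B)] \cite{CMR}. Rescaled planar Boltzmann maps with $n$ vertices converge in distribution, in the Gromov--Hausdorff--Prokhorov sense, to $\T/\{D^*=0\}$ with the image of Lebesgue measure, where $D^*$ is built from a stable excursion of duration $1$. This space has Hausdorff dimension $2\alpha$ almost surely.
\end{itemize}

\begin{lemma}\label{planar}
Jointly with the convergences in {\rm(A)}, the equivalence relation on corners converges to $\sim$ in the Hausdorff sense. In the case of a conditioned tree, $D_n$ also converges jointly to $D^*$.
\end{lemma}

\begin{proof}
We may assume that (A) holds almost surely. For a jump time $s$, let $r(s)$ be the first return time to $X_{s-}$. We use the following standard path properties (see \cite{CK,CMR}). The path takes values below $X_s$ just after $s$, and values below $X_{s-}$ both just before $s$ and just after $r(s)$. Moreover, the pairs $(s,r(s))$ are dense in $\{(s,t):s<t,\ s\sim t\}$. The density property holds because, for rational $t$, the closed range of $s\mapsto\inf_{[s,t]}X$ has zero Lebesgue measure.

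The discrete jump that corresponds to $s$, and the first return to its starting level, give equivalent corners converging to $(s,r(s))$. By density, every pair in $\sim$ is a limit of equivalent corners. Conversely, suppose that equivalent corners converge to $s<t$. Along a subsequence, the common value of $W/\ell$ tends to some $x\in\{X_{s-},X_s\}\cap\{X_{t-},X_t\}$, and $X\geq x$ on $(s,t)$. The path properties show that $t$ is not a jump time and that $x=X_{s-}$. Hence $s\sim t$.

For a conditioned tree, let $D$ be a joint subsequential limit of $D_n$, and let $U,U'$ be independent uniform times. By Lemma \ref{subseq}, (B) and scaling, $D(U,U')$ and $D^*(U,U')$ have the same law. Since $D\leq D^*$, they are equal almost surely, and $D=D^*$ by continuity.
\end{proof}

\section{Decomposition of a mobile}

\subsection{Schemes, edges and gaps}

The mobile of $\m_n$ has $n-1$ white vertices and $b$ marked black vertices of degrees $h_{n,i}$. By \eqref{mu} and Euler's formula, its weight equals $z^{1-2g}\prod_iz^{h_{n,i}-1}\binom{2h_{n,i}-1}{h_{n,i}-1}$ times
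\begin{equation}\label{weight}
\bar w:=\mu(0)^{n-1}\prod_{v\text{ black, unmarked}}\mu(\deg v)\prod_{v\text{ black}}\binom{2\deg v-1}{\deg v-1}^{-1}.
\end{equation}
We view $\bar w$ as a measure on these mobiles.

Attach a new black leaf $\partial$ in the root corner. Then repeatedly delete all leaves other than $\partial$ and the marked vertices. In what remains, the \emph{nodes} are the marked vertices and the vertices of degree at least $3$. Erasing the other vertices of degree $2$ gives the \emph{scheme}. It is a one-face map of genus $g$, rooted at the leaf $\partial$, in which every unmarked node has degree at least $3$. There are finitely many schemes.

A scheme with $\nv$ nodes has $\nE=\nv+2g$ edges. Its corners at the nodes will be called \emph{gaps}, and there are $2\nE-1$ of them. We write $j_v$ for the degree of the node $v$ in the scheme. We orient each edge $e$ once and for all, from a half-edge $e^-$ to a half-edge $e^+$, with the root edge $e_0$ pointing away from $\partial$.

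Suppose that all nodes are black. Removing $\partial$ and the nodes leaves planar mobiles, which we code by labeled trees. The original mobile is then in bijection with its scheme and the following data.
\begin{itemize}
\item For each edge $e$, a labeled tree $T_e$ with a distinguished vertex $u_e$. The root and $u_e$ are the corners where the two ends of $e$ were attached. Let $\eta_e$ be the label of $u_e$ in $T_e$.
\item For each gap $a$, a length $k_a\geq1$, a sequence of $k_a$ label increments around the node, and the $k_a-1$ labeled trees grafted between successive increments.
\end{itemize}
The degree $k_v$ of a node in the mobile is the sum of the lengths of its gaps. The data satisfy three constraints. First, $k_v=h_{n,i}$ at the $i$-th marked node. Second, the sizes of all trees add up to $n-1$. Third, there is a function $y$ on half-edges with $y(e_0^-)=0$ and $y(e^+)-y(e^-)=\eta_e$, such that the increments in each gap $a$ add up to the difference $\nabla_ay$ of $y$ across $a$.

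Under this bijection, $\bar w$ is the restriction to these constraints of the product measure in which:
\begin{itemize}
\item each $(T_e,u_e)$ has measure $\B$;
\item the trees in the gaps have law $\GW$, and the increments have the law of $S_1$;
\item each node has the factor $p_{k_v}(0)^{-1}$, and each unmarked node has the further factor $\mu(k_v)$.
\end{itemize}
The contour of the mobile is obtained by following the face of the scheme. One side of $e$ contributes the corners of $T_e$ up to $u_e$, and the other side contributes those from $u_e$ on. A gap contributes the corners of its trees.

\subsection{Negligible configurations}

Set
$$\Xi_n:=n^{-1}N^{2g+b}\,\ell^{2g-1}\,(2\ell)^{-g}.$$
For $\delta\in(0,1)$, let $\gg_\delta$ be the set of mobiles whose nodes are all black, with $\delta\ell\leq k_a\leq\ell/\delta$ for every gap and $|T_e|\geq\delta n$ for every edge.

\begin{proposition}\label{domination}
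For large $n$, the total mass of $\bar w$ is at most $C\,\Xi_n$. Furthermore,
$$\lim_{\delta\to0}\limsup_{n\to\infty}\Xi_n^{-1}\,\bar w(\gg_\delta^c)=0.$$
\end{proposition}

\begin{proof}
Fix the scheme and the colors of the nodes. Replace each white node of degree $j$ by a black vertex with $j$ new white neighbors. Each of these keeps the label of the node, one of its $j$ edges towards the rest of the scheme, and the subtrees that follow this edge. The operation is injective and changes the size by a bounded amount. For an upper bound, we may therefore treat a white node as a node with constant weight, whose gaps have length $1$ and increment $0$.

Under $\B$, the number of ancestors of $u$ is distributed according to counting measure on $\{0,1,\ldots\}$. Each ancestor has $K$ children, the $I$-th of which leads to $u$. The pairs $(K,I)$ are independent, with $\P(K=k,I=i)=\mu(k)$ for $1\leq i\leq k$. We call their sequence the spine. The subtree at $u$ and the subtrees branching off the spine are independent with law $\GW$. Let $R$ be the maximum of $1$ and of the numbers $I\wedge(K-I)$ along the spine. There are at least $R$ such subtrees. Since $\P(I\wedge(K-I)>r)\geq cr^{1-\alpha}$, summing a geometric series gives
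\begin{equation}\label{spine}
\B(R\leq r)\leq Cr^{\alpha-1},\qquad r\geq1.
\end{equation}
Given the spine, the label of $u$ is a sum of independent values of bridges. A bridge of length $k$ takes the value $x$ at time $i$ with probability $p_i(x)p_{k-i}(-x)/p_k(0)$. So the conditional law of the label of $u$ has atoms at most $CR^{-1/2}$.

We now fix the gap lengths and the spines. The constraints on labels and on size then involve independent variables, and we treat them separately.

\smallskip\noindent\emph{Labels.} Let $\mathcal H$ be the graph whose vertices are the half-edges of the scheme and whose edges are the edges and the gaps of the scheme. It is connected and has $\nv+2g$ independent cycles. Each edge $f$ of $\mathcal H$ carries a probability $\nu_f$ on $\Z$, the law of the label increment along $f$. The label constraint contributes
$$H=\prod_vp_{k_v}(0)^{-1}\sum_{y}\prod_f\nu_f(\nabla_fy).$$
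For any spanning tree $\Theta$ of $\mathcal H$, summing first over the increments along $\Theta$ gives
\begin{equation}\label{kirch}
\sum_y\prod_f\nu_f(\nabla_fy)\leq\prod_{f\notin\Theta}\max\nu_f.
\end{equation}
Delete a longest gap at each node. The graph stays connected, and the factors of the deleted gaps in \eqref{kirch} compensate the factors $p_{k_v}(0)^{-1}$. There are two ways to complete the choice of $\Theta$. We can delete a set $E'$ of $2g$ edges of the scheme. Alternatively, since the edges of the scheme form a matching in $\mathcal H$, we can delete a set $A'$ of $2g$ further gaps. The number $c_v$ of gaps of $A'$ at $v$ is at most $j_v-1$.

Choose $\theta$ with $\alpha-1<\theta<\min(1,2\alpha-2)$, and set $\tau:=(1-\theta)/2$. A weighted geometric mean of the two bounds gives
$$H\leq C\prod_{e\in E'}R_e^{-\theta/2}\prod_{a\in A'}k_a^{-\tau}.$$
There are finitely many possible pairs $(E',A')$, so we may fix one.

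\smallskip\noindent\emph{Size.} By \eqref{forest}, the size constraint has probability at most
\begin{equation}\label{sizebound}
\frac Cn\prod_ee^{-cR_e/\ell}\prod_ve^{-ck_v/\ell}.
\end{equation}

\smallskip\noindent\emph{Summation.} The resulting bound is a product over edges and nodes. For $\gamma\in\{0,\theta/2\}$ we have $\gamma<\alpha-1$. Summing \eqref{spine} over dyadic scales gives
$$\B\big(R^{-\gamma}e^{-cR/\ell}\big)\leq C\ell^{\alpha-1-\gamma},\qquad\B\big(R^{-\gamma};R\leq\delta\ell\big)\leq C(\delta\ell)^{\alpha-1-\gamma}.$$
An unmarked black node contributes at most
$$C\sum_{k_1,\ldots,k_{j_v}\geq1}k^{-1-\alpha}e^{-ck/\ell}\prod_{i\leq c_v}k_i^{-\tau}\leq C\ell^{\,j_v-1-\alpha-c_v\tau},\qquad k=k_1+\cdots+k_{j_v}.$$
Indeed, the summand is decreasing in each variable. The corresponding integral converges because $\tau<1$ and
$$j_v-1-\alpha-c_v\tau\geq(j_v-1)(1-\tau)-\alpha\geq1+\theta-\alpha>0.$$
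A white node contributes a constant, which is negligible in comparison. A marked node contributes at most $C\ell^{\,j_v-1-c_v\tau}$. At marked and unmarked black nodes, the terms with a gap outside $[\delta\ell,\ell/\delta]$ contribute at most $\ve(\delta)$ times these bounds, where $\ve(\delta)\to0$ as $\delta\to0$.

We multiply the bounds, using $\sum_vj_v=2\nE-1$, $\nE-\nv=2g$ and $2g(\theta/2+\tau)=g$. The result is $C\,\Xi_n$. The same computation shows that mobiles with a white node, a gap outside $[\delta\ell,\ell/\delta]$, or an edge with $R_e\leq\delta\ell$, have mass at most $(\ve(\delta)+o(1))\Xi_n$.

It remains to consider an edge with $R_e>\delta\ell$ and $|T_e|<\delta'n$, where $\delta'<1/4$. Apply the second bound in \eqref{forest} to the subtrees of $T_e$, and the first bound to all other trees. This gives \eqref{sizebound} with the extra factor $C\delta'\delta^{-\alpha}$. We conclude by letting $\delta'\to0$ and then $\delta\to0$.
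\end{proof}

\section{The limiting space}

\subsection{Construction}\label{construction}

Let $\phi_t$ be the centered Gaussian density with variance $t$. We define a measure $\W$ by summing over all schemes the measure obtained in the following steps.
\begin{enumerate}
\item Choose gap lengths $\kappa_a>0$, with sum $\kappa_v$ at the node $v$. At an unmarked node, use the measure $\pi(\kappa_v)\prod_a\dd\kappa_a$. At the $i$-th marked node, use Lebesgue measure on all lengths but one, the last being determined by $\kappa_v=\lambda_i$.
\item For each gap, sample an independent stable forest $(X^a,Z^a)$ of width $\kappa_a$. Let $\sigma_a$ be its duration.
\item For $e\neq e_0$, choose $\sigma_e$ according to $\varrho(\sigma)\,\dd\sigma$. Define $\sigma_{e_0}$ by requiring that all the $\sigma_a$ and $\sigma_e$ add up to $1$, and multiply by $\varrho(\sigma_{e_0})$.
\item For each edge, sample an independent stable excursion $(X^e,Z^e)$ of duration $\sigma_e$ and a uniform time $u_e\in[0,\sigma_e]$.
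\item Set $y(e_0^-)=0$ and $y(e^+)=y(e^-)+Z^e_{u_e}$. Choose the values $y(e^-)$, $e\neq e_0$, according to Lebesgue measure, and multiply by $\prod_v\phi_{\kappa_v}(0)^{-1}\prod_a\phi_{\kappa_a}(\nabla_ay)$.
\item For each gap, sample an independent Brownian bridge $\beta_a$ of duration $\kappa_a$ between the values of $y$ before and after $a$.
\end{enumerate}
The measure $\W$ is nonzero and depends only on $(\alpha,g,\lambda)$. We show below that its total mass $|\W|$ is finite, and we work under $\W/|\W|$.

Following the face of the scheme, concatenate the intervals $[0,u_e]$, $[u_e,\sigma_e]$ and $[0,\sigma_a]$. They form a circle $\T$ of length $1$. Define a continuous function $Z$ on $\T$ by $y(e^-)+Z^e_t$ on the two intervals of $e$, and by $\beta_a(-\inf_{[0,t]}X^a)+Z^a_t$ on the interval of $a$. Let $\sim$ be the union of the relations defined by the paths $X^e$ and $X^a$, where the two copies of $u_e$ are related. Finally, set
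$$\S:=\T/\{D^*=0\},$$
with the metric $D^*$ and the image $\mathrm{Vol}$ of Lebesgue measure.

\subsection{Convergence of the coding}

\begin{proposition}\label{coding}
The measure $\W$ is finite, and the total mass of $\bar w$ is asymptotic to $|\W|\,\Xi_n$. The labeled contour of $\m_n$ converges in distribution to $(Z,\sim)$. The leaves of its trees are asymptotically uniformly spread on $\T$.
\end{proposition}

\begin{proof}
We first restrict to $\gg_\delta$, and follow the steps of the construction.

Since $N\ell\,\mu(k)\sim\pi(k/\ell)$, the measure of the rescaled gap lengths converges to that of step 1, after division by $\ell^{j_v-1}/N$ at each unmarked node and by $\ell^{j_v-1}$ at each marked node. The forests in the gaps converge by (A), jointly with their sizes. For $e\neq e_0$, it follows from (A) and \eqref{Bsize} that $(\ell/N)\B$, restricted to sizes in $[\delta n,n]$, converges to the corresponding measure of steps 3 and 4. The size of $T_{e_0}$ is determined by the other sizes. By \eqref{Bsize} it contributes $\varrho(\sigma_{e_0})N/(n\ell)$, up to a factor tending to $1$ uniformly, and (A) applies given this size.

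Next, fix the gap lengths and the $\eta_e$, and assume that their rescaled values converge. The function $y$ has weight $\prod_vp_{k_v}(0)^{-1}\prod_ap_{k_a}(\nabla_ay)$ and has $\nE-1$ free coordinates. Apply \eqref{kirch} with a spanning tree that contains all edges of the scheme. Each of the $\nv+2g$ omitted gaps contributes at most $C\ell^{-1/2}$. So the total weight is at most $C\ell^{-g}$, uniformly in the $\eta_e$. The same argument shows that $\ell^g$ times the weight of $\{\max|y|>A\sqrt\ell\}$ is uniformly small for large $A$, because the rescaled increments along the spanning tree are tight. By the local limit theorem, $(2\ell)^g$ times the measure of $y/\sqrt{2\ell}$ therefore converges weakly to the measure of step 5. Given $y$, the walks in the gaps converge to the bridges of step 6.

The product of the normalizing factors is
$$N^{-(\nv-b)}\,\ell^{\,2\nE-1-\nv}\,(N/\ell)^{\nE}\,n^{-1}\,(2\ell)^{-g}=\Xi_n.$$
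By bounded convergence, the restriction of $\Xi_n^{-1}\bar w$ to $\gg_\delta$ converges weakly to the restriction of $\W$ to $\{\delta\leq\kappa_a\leq1/\delta,\ \sigma_e\geq\delta\text{ for all }a,e\}$. Proposition \ref{domination} allows us to let $\delta\to0$. This proves that $\W$ is finite and that $\Xi_n^{-1}\bar w$ converges to $\W$.

The labels converge by concatenation. Equivalent corners always belong to the same tree, so the relation converges by Lemma \ref{planar}. Here we use that $u_e$ is almost surely related to no other time of $[0,\sigma_e]$. Finally, the leaves are uniformly spread in each edge tree and in each forest.
\end{proof}

\section{Passage to the limit}

\subsection{Paths avoiding the boundary of a piece}

This section and the next one are deterministic. Let $(\cc_n)$ and $(\cc'_n)$ be two sequences of labeled contours that converge, together with their distances, to $(Z,\sim,D)$ and $(Z',\sim',D')$.

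A \emph{common piece} is a union $P_n$ of a fixed number of disjoint intervals of $\cc_n$, each identified in an order-preserving way with an interval of $\cc'_n$, these being also disjoint. We require that:
\begin{itemize}
\item $P_n$ is a union of equivalence classes in both contours, and the two relations agree on it;
\item the two labelings agree on $P_n$ up to an additive constant;
\item the intervals converge to nondegenerate arcs in both circles.
\end{itemize}
We write $P$ for the union of these arcs, viewed in either circle, and we shift labels so that $Z=Z'$ on $P$.

The two \emph{seams} of an arc $[s_-,s_+]$ are the closed sets
$$\Big\{t\in[s_-,s_+]:Z_t=\min_{[s_-,t]}Z\Big\}\quad\text{and}\quad\Big\{t\in[s_-,s_+]:Z_t=\min_{[t,s_+]}Z\Big\}.$$
For $s,t$ in the same seam, $D^\circ(s,t)=|Z_s-Z_t|$. Hence, by Lemma \ref{subseq},
\begin{equation}\label{seam}
D(s,t)=D^*(s,t)=|Z_s-Z_t|.
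\end{equation}
Let $\partial P$ be the union of the seams of the arcs of $P$. It contains their endpoints. We define $\partial P_n$ in the same way from the discrete labels. All limit points of $\partial P_n$ belong to $\partial P$.

\begin{lemma}\label{local}
Assume that $(Z',\sim',D')$ is maximal. Let $s\in P$ and $r:=D^*(s,\partial P)$. Then $D'(s,\partial P)=r$. The sets $\{t:D(s,t)<r\}$ and $\{t:D'(s,t)<r\}$ are the same subset of $P$, and on this subset
$$D(s,t)=D'(s,t)=D^*(s,t).$$
\end{lemma}

\begin{proof}
We first compare chains, as in \cite[Section 4.3]{LGR}. We claim that
\begin{equation}\label{chains}
D'(s,t)<r\quad\Longrightarrow\quad t\in P\setminus\partial P\ \text{ and }\ D^*(s,t)\leq D'(s,t).
\end{equation}
Since $D'=D'^*$, there is a chain $s=s_0,t_0,\ldots,s_p,t_p=t$ in the second circle whose total cost is less than $r$ and arbitrarily close to $D'(s,t)$. We show by induction that each of its points lies in $P$, at a $D^*$-distance from $s$ that is at most the cost accumulated so far. Such a point is not in $\partial P$.

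Suppose that this holds for $s_i$, and let $[s_-,s_+]$ be the arc of $P$ that contains $s_i$. Let $A$ be an arc between $s_i$ and $t_i$ that realizes $D'^\circ(s_i,t_i)$. Suppose that $A$ contains $[s_i,s_+]$, and let $u$ minimize $Z$ on $[s_i,s_+]$. Then $u\in\partial P$, and
$$D^\circ(s_i,u)\leq Z_{s_i}-Z_u\leq D'^\circ(s_i,t_i).$$
This gives $D^*(s,\partial P)<r$, a contradiction. Likewise $A$ does not contain $[s_-,s_i]$. So $A\subset(s_-,s_+)$ and $D^\circ(s_i,t_i)\leq D'^\circ(s_i,t_i)$, which proves the assertion for $t_i$.

The pair $(t_i,s_{i+1})$ is a limit of equivalent corners of $\cc'_n$. The first corner lies in $P_n$ for large $n$. Hence so does the second, and the two corners are equivalent in $\cc_n$. Thus $s_{i+1}\in P$ and $t_i\sim s_{i+1}$. This proves \eqref{chains}, and shows that $r':=D'(s,\partial P)\geq r$.

We now compare paths. A corner $i\in P_n\setminus\partial P_n$ has, within its interval, a smaller label on each side. So its successor, and all corners whose successor is $i$, lie in that interval and are the same in both contours. Consequently, a vertex of $P_n$ with no corner in $\partial P_n$ has the same neighbors in $G(\cc_n)$ and in $G(\cc'_n)$.

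Take corners converging to $s$, and let $r''<r'$. For large $n$, the ball of radius $r''\sqrt{2\ell}$ around the corresponding vertex of $G(\cc'_n)$ contains no vertex with a corner in $\partial P_n$. By induction on the radius, it is also the ball of that radius in $G(\cc_n)$, with the same distances from the center. Passing to the limit, the sets $\{D(s,\cdot)<r'\}$ and $\{D'(s,\cdot)<r'\}$ coincide, and $D(s,\cdot)=D'(s,\cdot)$ on them. In particular, $r\geq D(s,\partial P)\geq r'$, so $r=r'$. Finally, \eqref{chains} and the bound $D\leq D^*$ give the last equality of the lemma.
\end{proof}

\subsection{The key technical result}

\begin{proposition}\label{transfer}
Suppose that $\cc_n$ is covered by a fixed finite number of pieces, each of which is common to $(\cc_n)$ and to some sequence with a maximal limit. Then $(Z,\sim,D)$ is maximal.
\end{proposition}

\begin{proof}
Let $\Pi$ be the projection from $\T$ onto the compact space $\S^*:=\T/\{D^*=0\}$. Both $D$ and $Z$ are well defined on $\S^*$. The images of the finitely many seams are closed, and we still call them seams. If $x\in\S^*$ lies on no seam, Lemma \ref{local} gives $r_x>0$ such that
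\begin{equation}\label{good}
D(x,x')<r_x\quad\Longrightarrow\quad D^*(x,x')=D(x,x').
\end{equation}

We first prove that $D$ separates the points of $\S^*$. Let $D(s,t)=0$. Take geodesics of $G(\cc_n)$ between corners converging to $s$ and $t$. Let $K_n\subset\S^*$ be the image of the set of all corners of the vertices on the $n$-th geodesic.

The $D^*$-distance between two equivalent corners tends to $0$ uniformly, because $D^*$ is continuous and vanishes on $\sim$. The $D^\circ$-distance between a corner and its successor also tends to $0$ uniformly, as does the one between two corners with minimal label. So any two points of $K_n$ are joined within $K_n$ by steps of size $o(1)$. A subsequential Hausdorff limit $K$ of $K_n$ is therefore connected, and it contains $\Pi(s)$ and $\Pi(t)$.

Moreover $D$ vanishes on $K\times K$, so $Z$ is constant on $K$. By \eqref{seam}, each seam contains at most one point of $K$. If $K$ had more than one point, it would be infinite and would contain a point $x$ on no seam. Then \eqref{good} would force $K=\{x\}$. Hence $\Pi(s)=\Pi(t)$.

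Thus $D$ is a continuous metric on the compact space $\S^*$, and it induces the same topology as $D^*$. Let $\gamma:[0,a]\to\S^*$ be a $D$-geodesic with unit speed. The function $F(u):=D^*(\gamma(0),\gamma(u))$ is continuous. Let $u_0$ be the largest $u$ such that $F(u)\leq u$, and suppose that $u_0<a$.

If $\gamma(u_0)$ lies on a seam that $\gamma$ visits again at some time $u_1>u_0$, then \eqref{seam} gives $F(u_1)\leq u_1$. Otherwise, since the seams are closed and finitely many, $\gamma$ avoids them on some interval $(u_0,u_1]$. By \eqref{good}, each $u$ in this interval satisfies $|F(u')-F(u)|\leq|u'-u|$ for $u'$ close to $u$. So $F$ is $1$-Lipschitz on $[u_0,u_1]$, and again $F(u_1)\leq u_1$. Both cases contradict the definition of $u_0$. Hence $F(a)\leq a$, which proves that $D^*\leq D$.
\end{proof}

\subsection{Planar copies of the pieces}

We return to the contour of $\m_n$, on the event $\gg_\delta$. Split the trees of each gap into two consecutive groups whose numbers differ by at most one. We call each group a \emph{half-gap}, and we record with each tree the label increment that precedes it. Our pieces are the half-gaps, each consisting of one interval, and the trees $T_e$, each consisting of two intervals. They cover the contour, and each is a union of equivalence classes.

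\begin{lemma}\label{copies}
Let $\ve>0$. On an enlarged probability space, there are a constant $C$ and events $\mathcal E_n\subset\gg_\delta$, for some $\delta>0$, such that $\P(\mathcal E_n)\geq1-\ve$ for large $n$ and the following holds. On $\mathcal E_n$, each piece appears, with its labels and its relation, as a union of classes in the contour of a labeled tree $T'$. For every set $A$ of labeled trees,
\begin{equation}\label{dom}
\P(T'\in A,\ \mathcal E_n)\leq C\,\ell\;\GW\big(T\in A,\ n/C\leq|T|\leq Cn\big).
\end{equation}
\end{lemma}

\begin{proof}
By Propositions \ref{domination} and \ref{coding}, we may choose $\delta$ so that $\P(\gg_\delta)\geq1-\ve/2$ for large $n$. Constants may now depend on $\delta$. We fix the scheme and one piece, and bound the law of this piece on $\gg_\delta$ by summing $\bar w$ over all other data.

Every gap retains at least $c\ell$ increments that do not belong to the piece. Use \eqref{kirch} with a spanning tree containing all edges of the scheme. Whatever the piece and the $\eta_e$ are, the label constraint contributes at most $C\ell^{-g}$. Next, there is a half-gap other than the piece, and it has at least $c\ell$ trees. By \eqref{forest}, summing over these trees shows that the size constraint contributes at most $C/n$. The gap lengths and the remaining edges have bounded mass after the normalizations used in Proposition \ref{coding}. Dividing by the total mass of $\bar w$ gives the following two bounds on $\gg_\delta$.
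\begin{itemize}
\item The law of $(T_e,u_e)$ is at most $C(\ell/N)\B$ restricted to sizes in $[\delta n,n]$.
\item The law of a half-gap is at most $C$ times a mixture of the laws $\mathbb F_k$, $k\leq\ell/\delta$. Here $\mathbb F_k$ is the law of $k$ independent pairs, each made of a copy of $S_1$ and an independent tree with law $\GW$.
\end{itemize}

For an edge, take $T'=T_e$, and double the corner $u_e$ in its contour. Outside an event of vanishing probability, $T_e$ has at most $2N$ vertices. Summing over $u_e$ then gives \eqref{dom}.

For a half-gap, let $\mathbb G$ be the law $\GW$ conditioned on the existence of a vertex with at least $2\ell/\delta$ children. By (A), a forest of $\lfloor\ell\rfloor$ trees has such a vertex with probability bounded below. Hence $\mathbb G\leq C\ell\,\GW$. Under $\mathbb G$, let $u$ be the first such vertex in depth-first order, and let $K$ be its number of children. Given $K$ and the part of the tree outside the descendants of $u$, the subtrees of these children are independent with law $\GW$. Thus, for $k\leq\ell/\delta$, the first $k$ increments and subtrees at $u$ have conditional density
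$$p_{K-k}(-x)/p_K(0)$$
with respect to $\mathbb F_k$, where $x$ is the sum of the $k$ increments. For any fixed $M$, the local limit theorem bounds this density below on $\{|x|\leq M\sqrt\ell\}$.

On that event, construct $T'$ as follows. Sample $K$ and the part outside the descendants of $u$ from $\mathbb G$. Use the half-gap for the first $k$ increments and subtrees at $u$. Sample the rest from its conditional law under $\mathbb G$. The law of $T'$ on the event considered is then at most $C\,\mathbb G$. Since $k<K$, none of the inserted subtrees is rooted at the last child of $u$, so they form a union of classes.

The event $\{|x|>M\sqrt\ell\}$ has small probability when $M$ is large. Finally, $|T|/n$ is tight in $(0,\infty)$ under $\mathbb G$. For large sizes this follows from \eqref{size}, and for small sizes from (A) applied to the subtrees at $u$. Removing finitely many events of small probability from $\gg_\delta$ gives $\mathcal E_n$.
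\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $d_{\rm gr}$ be the graph distance and $\mathrm{vol}_n$ the uniform probability measure on the vertex set of $\m_n$. Then
$$\Big(V(\m_n),\,(2\ell_n)^{-1/2}d_{\rm gr},\,\mathrm{vol}_n\Big)\xrightarrow[n\to\infty]{(d)}(\S,D^*,\mathrm{Vol})$$
in the Gromov--Hausdorff--Prokhorov topology, where $\S$ is the space of Section \ref{construction}. Its law depends only on $(\alpha,g,\lambda)$, and its Hausdorff dimension is $2\alpha$ almost surely. If $b=0$, the total weight of rooted bipartite maps of genus $g$ with $n$ vertices is asymptotic to $2^{1-g}z\,|\W|\,(n^2\ell_n)^{g-1}$.
\end{theorem}

\begin{proof}
By Proposition \ref{coding} and Lemma \ref{subseq}, the contours of $\m_n$ are tight jointly with their distances. Consider a subsequential limit $(Z,\sim,D)$. The law of $(Z,\sim)$ is that of Section \ref{construction}, so the convergence will follow if $D=D^*$ almost surely.

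Fix $\ve>0$ and apply Lemma \ref{copies}. By \eqref{size} and Lemma \ref{planar}, under the measure on the right-hand side of \eqref{dom}, contours and distances converge weakly to a finite mixture of planar limits over their durations. This mixture is carried by maximal triples. So the trees $T'$ are tight on $\mathcal E_n$, and their subsequential limits are maximal, since the bound \eqref{dom} passes to weak limits.

Extract a further subsequence along which we have joint convergence of the scheme, the indicator of $\mathcal E_n$, all contours and distances, and the endpoints of all pieces. By the Skorokhod representation theorem, we may assume that this convergence is almost sure. With probability at least $1-\ve$, the event $\mathcal E_n$ then holds for all large $n$. The limiting arcs are nondegenerate by Proposition \ref{coding}. On this event, Proposition \ref{transfer} applies and gives $D=D^*$. Since $\ve$ is arbitrary, $D=D^*$ almost surely. Each white vertex corresponds to exactly one leaf, so Lemma \ref{subseq} also gives the convergence of the measures.

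We turn to the dimension, and argue on the same event. If $s\in P$ and $r=D^*(s,\partial P)>0$, we may apply Lemma \ref{local} at every point within distance $r/3$ of $s$. This shows that the open balls of radius $r/3$ around $s$ in $\S$ and in the planar space associated with $P$ are isometric. By \eqref{seam}, seams have dimension at most $1$. The rest of $\S$ is covered by countably many of these balls, so $\dim\S\leq2\alpha$ by (B).

Conversely, the piece $T_e$ covers the whole contour of its planar copy. That planar space, minus its four seams, has dimension $2\alpha$ by (B). It is covered by countably many balls that are isometric to balls of $\S$. Hence $\dim\S\geq2\alpha$.

Finally, let $b=0$. By \eqref{weight} and Proposition \ref{coding}, the total weight of rooted maps with a distinguished vertex is asymptotic to $2z^{1-2g}|\W|\,\Xi_n$. Dividing by $n$ gives the last assertion.
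\end{proof}

\end{document}
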